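\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\pa}{\partial}
\newcommand{\step}[2]{\medskip\noindent{\sc Step #1.}\quad #2\par\nopagebreak\noindent}

\begin{document}

\title{Non-ergodicity of the $N$-vortex Hamiltonian system\\ in planar domains at every energy}
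\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Onsager's statistical theory of two-dimensional turbulence assumes that $N$ point vortices in a bounded domain $\Om\subset\C$, governed by
\[
\Ga_k\dot z_k=-i\nabla_{z_k}H_\Om(z),\quad k=1,\dots,N,
\]
move ergodically on their energy surface. We prove that this hypothesis fails for every bounded Lipschitz domain, every $N\ge3$, all nonzero strengths $\Ga_k$ and every value of the energy. Each energy surface contains a set of positive Liouville measure which is filled with quasiperiodic invariant tori. The domain may have corners and holes, and the total strength may vanish. On the tori the vortices form a nested, rapidly rotating cluster which travels along the boundary; in the neutral case one vortex stays apart from it. We obtain the same conclusion for the neutral gas of unit vortices on a flat torus, at every energy and every nonzero impulse.
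\end{abstract}

\section{Introduction}\label{sec:intro}

Consider an ideal fluid in a bounded domain $\Om\subset\C$ whose vorticity is concentrated at $N$ distinct points $z_1,\dots,z_N$, with strengths $\Ga_k\in\R\setminus\{0\}$. In a suitable unit of time these points solve
\[
\Ga_k\dot z_k=-i\nabla_{z_k}H_\Om(z),\quad k=1,\dots,N. \tag{HS}
\]
This system is Hamiltonian for the symplectic form $\sum_k\Ga_k\,dA(z_k)$, where $dA$ is the area form. Write the Dirichlet Green's function of $\Om$ and the Robin function as
\[
G(z,w)=\log\frac1{|z-w|}-g(z,w),\qquad h(z)=g(z,z).
\]
Then
\begin{equation}\label{eq:H}
H_\Om(z)=\sum_{j<k}\Ga_j\Ga_kG(z_j,z_k)-\frac12\sum_{k}\Ga_k^2h(z_k)
 +q\Big(\sum_k\Ga_kU(z_k)\Big).
\end{equation}
The last term is present only if $\Om$ has holes. The components of $U$ are the harmonic measures of the inner boundary curves, and $q$ is a quadratic polynomial which depends on the circulations around them; see \cite{lin,flucher-gustafsson}. We allow any polynomial with $q(0)=0$.

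In 1949 Onsager \cite{onsager} observed that the phase space of (HS) has finite volume, so that the microcanonical temperature is negative at high energy. He explained in this way the formation of large coherent vortices. The link between his statistics and the dynamics is the hypothesis that the motion on an energy surface is ergodic. The equilibrium theory has since been made rigorous in the mean field limit \cite{clmp,eyink-spohn}. We refer to \cite{eyink-sreenivasan} for the history and for a discussion of the ergodic hypothesis.

The basic result against ergodicity is due to Khanin \cite{khanin}. It concerns the whole plane, where he constructed a set of positive measure of quasiperiodic motions by adding vortices at larger and larger distances; see also \cite{celletti-falcolini,lim}. In a domain, Gebhard and Ortega \cite{gebhard-ortega} used invariant curves to obtain stable periodic motions of two vortices. Two vortices in a domain are also the subject of the recent preprint \cite{fejoz-wang} of F\'ejoz and Wang. For general $N$, Ibrahim and Shen \cite{ibrahim-shen} study the stability of hierarchical configurations over long times, in the plane and in bounded simply connected domains. Estimates over finite times, however, cannot decide ergodicity. For six vortices on a flat torus Weiss and McWilliams \cite{weiss-mcwilliams} reported numerical evidence of non-ergodicity, but Esler \cite{esler} found that this evidence disappears once the conservation of impulse is taken into account. To our knowledge the question has remained open for $N\ge3$ vortices of prescribed energy in a general bounded domain, which is Onsager's setting.

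We show that the answer is negative for all $N\ge3$, all strengths, all energies and all Lipschitz domains. Three difficulties prevent a direct transfer of Khanin's construction. The first is that the energy is given. If the strengths have one sign, a tight cluster in the interior of $\Om$ has very high energy, so on a fixed energy surface there is no obvious small parameter. The second is that a neutral system, the case of most physical interest, has no center of vorticity and does not behave like a single vortex. The third is that in a domain with corners the Hamiltonian has no uniform bounds of analyticity along the boundary.

Our starting point is the idea of Bartsch and Dai \cite{bartsch-dai}. They rescale (HS) near the collision set. There the Hamiltonian splits into the Hamiltonian of the plane, which drives the fast rotation of a small cluster, and a multiple of the Robin function, which controls the position of the cluster. Eliminating the fast motion, they find periodic solutions near critical points of $h$. Further periodic solutions of this kind were obtained in \cite{bartsch-sacchet,gebhard}, and periodic solutions near a smooth boundary in \cite{bartsch-dai-gebhard}.

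We apply this splitting to a nested cluster as in \cite{khanin}, and we place the cluster on a level line of $h$ close to the boundary. If a cluster is shrunk together with its distance $r$ from the boundary, then its energy behaves like
\begin{equation}\label{eq:balance}
\Big(\frac12\Big(\sum_k\Ga_k\Big)^2-\sum_{j<k}\Ga_j\Ga_k\Big)\log r
=\frac12\sum_k\Ga_k^2\,\log r .
\end{equation}
This tends to $-\infty$ whatever the signs are. On the other hand, among three vortices two have the same sign, and tightening this pair drives the energy to $+\infty$. We balance the two effects. Every energy surface then contains regions in which all $N$ frequencies have different orders of magnitude. In these regions we eliminate the angles one after another, using the position along the boundary as time, and apply a KAM theorem.

\section{Statement of results}\label{sec:results}

A bounded domain is called Lipschitz if near each boundary point it coincides, after a rotation, with the region above the graph of a Lipschitz function. Let $\Si_E$ be the set of regular points of $H_\Om$ with energy $E$. It carries the Liouville measure, that is, the surface measure divided by $|\nabla H_\Om|$. We call (HS) ergodic on $\Si_E$ if every measurable union of orbits is a null set or the complement of a null set. This definition does not require the measure to be finite or the flow to be complete.

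We write $\T=\R/2\pi\Z$. A \emph{KAM torus} of a system with $N$ degrees of freedom is an embedded, invariant, real analytic $N$-torus on which the flow is analytically conjugate to a linear flow on $\T^N$ with Diophantine frequency vector.

\begin{Thm}\label{thm:main}
Let $\Om\subset\C$ be a bounded Lipschitz domain and let $\Ga_1,\dots,\Ga_N\ne0$. Suppose that $N\ge3$, or that $N=2$ and $\Ga_1\Ga_2>0$. Then for every $E\in\R$ the KAM tori of (HS) cover a subset of $\Si_E$ of positive measure, and (HS) is not ergodic on $\Si_E$.

More precisely, there are nonempty open sets $\cO_\de\subset\Si_E$ of finite measure, $0<\de<\de_0$, such that the KAM tori contained in $\cO_\de$ cover a proportion of $\cO_\de$ which tends to $1$ as $\de\to0$. On $\cO_\de$ all vortices, with one exception if $\sum_k\Ga_k=0$, lie at distance $o(1)$ from each other and from $\pa\Om$.

If $N=2$ and $\Ga_1\Ga_2<0$, the conclusion of the first paragraph holds for all sufficiently negative $E$.
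\end{Thm}

\begin{Rem}
a) The theorem needs no genericity assumption. It covers rectangles and other polygons, convex domains, and the neutral gas with $\Ga_k=\pm1$. Since $E$ is arbitrary, it applies at positive and at negative temperature.

b) The failure of ergodicity is visible in the distribution of vorticity. Given $E$ and a compact subset of $\Om$, there is a set of positive measure in $\Si_E$ on which at least $N-1$ vortices never enter this subset.

c) We do not obtain a lower bound for the microcanonical probability of the tori which is uniform in $N$. Thus the theorem does not exclude an approximate form of ergodicity in the limit $N\to\infty$. For two vortices of opposite sign the remaining energies are left open.
\end{Rem}

The method also applies to the doubly periodic gas studied in \cite{weiss-mcwilliams,esler}. Let $X$ be the quotient of $\C$ by a lattice, and let $G_X$ be its Green's function, so that $G_X(z)+\log|z|$ is analytic near $0$. Let $N$ be even, with $N/2$ strengths equal to $1$ and $N/2$ equal to $-1$. The Hamiltonian is $H_X=\sum_{j<k}\Ga_j\Ga_kG_X(z_j-z_k)$, and the impulse $\sum_k\Ga_kz_k\in X$ is conserved. Fixing its value $P$ and dividing by the translations, one obtains a reduced system with $N-2$ degrees of freedom.

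\begin{Thm}\label{thm:torus}
Let $N\ge4$ be even. For every $P\in X\setminus\{0\}$ and every $E\in\R$ the KAM tori of the reduced system cover a subset of positive measure of the surface of energy $E$. In particular the reduced system is not ergodic on this surface.
\end{Thm}

\section{Preliminaries}\label{sec:prelim}

Let $\pa_0\Om$ be the outer boundary curve of $\Om$, let $L$ be its length, and set
\[
D(z)=\operatorname{dist}(z,\pa_0\Om),\qquad R(z)=e^{-h(z)}.
\]
If $\Om$ is simply connected then $R$ is the conformal radius. By the exterior cone condition there is $\alpha\in(0,1]$ such that
\begin{equation}\label{eq:holder}
G(z,w)+|U(z)|=O\big(D(z)^\alpha\big)\quad\text{as }D(z)\to0,
\end{equation}
uniformly for $w$ in a compact subset of $\Om$. Whenever we speak of holomorphic extensions, the plane is regarded as $\R^2\subset\C^2$.

\begin{Lem}\label{lem:robin}
There are a set $\cN=\{z\in\Om:D(z)<D_0\}$ and constants $c,C>0$ such that the following holds for all small $r>0$.
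\begin{itemize}
\item[a)] In $\cN$ we have $D\le R\le4D$ and $c\le|\nabla R|\le C$.
\item[b)] The set $\gamma_r=\{z\in\cN:R(z)=r\}$ is a single closed curve with length in $[c,C]$. The area $\cA(r)$ of $\{z\in\cN:R(z)<r\}$ satisfies $\cA(r)/r\to L/2$ as $r\to0$.
\item[c)] For $z\in\gamma_r$ the function $g(z+r\xi,z+r\xi')+\log r$ extends holomorphically to $|\xi|,|\xi'|<c$, and is bounded there by $C$. The functions $U(z+r\xi)$ and $G(z+r\xi,w)$ extend holomorphically to $|\xi|<c$ and to $w$ in a fixed complex neighborhood of any given compact subset of $\Om$. These extensions are $O(r^\alpha)$.
\end{itemize}
\end{Lem}

\begin{proof}
Let $\Om_0$ be the Jordan domain bounded by $\pa_0\Om$. The function $R$ increases with the domain. Comparing $\Om$ with a disc and with $\Om_0$, and using Koebe's one-quarter theorem, we get $D\le R\le4D$ near $\pa_0\Om$.

Cover $\pa_0\Om$ by finitely many rectangular charts in which $\Om$ has the form $\{y>\phi(x)\}$, each compactly contained in a larger chart of this kind. Consider points $z_j$ in one chart with $D_j=D(z_j)\to0$. By the Arzel\`a--Ascoli theorem a subsequence of the domains $(\Om_0-z_j)/D_j$ converges, in the sense of kernels, to the region $\Om_\infty$ above an entire Lipschitz graph. This region contains the unit disc. We claim that along the subsequence
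\begin{equation}\label{eq:blowup}
g(z_j+D_j\xi,z_j+D_j\xi')+\log D_j\to g_\infty(\xi,\xi')
\end{equation}
locally uniformly in $\Om_\infty\times\Om_\infty$, where $g_\infty$ is the regular part of the Green's function of $\Om_\infty$. If $\Om=\Om_0$ this follows from the convergence of the Riemann maps, which is Carath\'eodory's kernel theorem \cite[Theorem~1.8]{pommerenke}. In general the regular parts for $\Om$ and $\Om_0$ differ at $(z,w)$ by $O(D(w)^\alpha)$, by the maximum principle and \eqref{eq:holder} for $\Om_0$. This proves the claim. Since the functions are harmonic, their derivatives converge as well. Hence $R(z_j+D_j\xi)/D_j$ converges in $C^1_{loc}$ to the conformal radius $R_\infty$ of $\Om_\infty$.

Upward translations map $\Om_\infty$ into itself, so $\psi=\pa_y\log R_\infty\ge0$. Differentiating Liouville's equation $\Delta\log R_\infty=-4R_\infty^{-2}$ (see \cite{bandle-flucher}) gives $\Delta\psi=8R_\infty^{-2}\psi$. The function $\psi$ does not vanish identically, because $R_\infty\to\infty$ along upward rays. By the strong maximum principle $\psi>0$. As the sequence $z_j$ was arbitrary, we conclude that
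\begin{equation}\label{eq:mono}
\pa_yR\ge c\quad\text{and}\quad|\nabla R|\le C\qquad\text{near $\pa_0\Om$ in each chart.}
\end{equation}
This proves a).

By \eqref{eq:mono}, in each chart $\gamma_r$ is the graph of a function $y_r$ with bounded slope, and $0<y_r-\phi=O(r)$. If two charts share a point of $\pa_0\Om$, the corresponding arcs overlap for small $r$. Since $\pa_0\Om$ is connected, $\gamma_r$ is a single closed curve, and its length is bounded above and below. Suppose that $\phi$ is differentiable at $x$. Then the limit domain for the points $(x,y_r(x))$ is a half-plane, whose conformal radius is twice the distance from the boundary. Therefore
\[
\frac{y_r(x)-\phi(x)}r\to\frac12\sqrt{1+\phi'(x)^2}.
\]
This holds for almost every $x$. A partition of unity and dominated convergence yield b).

By \eqref{eq:blowup} and a), the first function in c) is uniformly bounded for real $|\xi|,|\xi'|\le1/8$. The other two are $O(r^\alpha)$ there by \eqref{eq:holder}. All three are harmonic in each variable, so Poisson's formula provides the extensions and their bounds.
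\end{proof}

Next we introduce symplectic coordinates near $\gamma_r$. The mean value over $\tau\in\T$ is denoted by $\langle\,\cdot\,\rangle$.

\begin{Lem}\label{lem:coord}
There are $s_0,s_1,C>0$ and, for small $r$, analytic embeddings $\Psi_r:\T\times(-s_0,s_0)\to\Om$ with $\Psi_r(\T\times\{0\})=\gamma_r$ and with the following properties.
\begin{itemize}
\item[a)] $\Psi_r^*\,dA=r\,d\tau\wedge dv$.
\item[b)] For every real $\tau_0$ the map $\big(\Psi_r(\tau,v)-\Psi_r(\tau_0,0)\big)/r$ extends holomorphically to $|\tau-\tau_0|<s_0r$, $|v|<s_0$. Its values satisfy $|\xi|<c/2$, with $c$ as in Lemma~\ref{lem:robin}.
\item[c)] The equation $R(\Psi_r(\tau,v))=rt$ has a holomorphic solution $v=f_r(\tau,t)$ for $|\operatorname{Im}\tau|<s_1r$, $|t-1|<s_1$. It satisfies $f_r(\tau,1)=0$, $|f_r|<s_0/2$ and $1/C\le|\pa_tf_r|\le C$. Moreover, uniformly in $t$,
\[
\langle f_r\rangle(t)\to\frac L{4\pi}(t-1)\quad\text{as }r\to0.
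\]
\end{itemize}
\end{Lem}

\begin{proof}
Let $\ell$ be the length of $\gamma_r$ and $\mathbf n=\nabla R/|\nabla R|$. Parametrize $\gamma_r$ by a solution of $\gamma'=-i\frac\ell{2\pi}\mathbf n(\gamma)$, and let $\kappa(\tau)$ be its curvature. The map $(\tau,y)\mapsto\gamma(\tau)+y\,\mathbf n(\gamma(\tau))$ pulls $dA$ back to $\frac\ell{2\pi}(1-\kappa y)\,d\tau\wedge dy$. The substitution
\[
rv=\frac\ell{2\pi}\Big(y-\frac{\kappa y^2}2\Big)
\]
defines $\Psi_r$ and gives a).

Now use the variables $\xi=(z-\gamma(\tau_0))/r$ and $(\tau-\tau_0)/r$. By Lemma~\ref{lem:robin} the function $R/r$ is holomorphic and bounded on a fixed ball, and its gradient at $\xi=0$ is bounded away from zero. Hence the rescaled curve, its normal and $r\kappa$ are holomorphic and bounded on a fixed disc. The inverse function theorem yields b) and the function $f_r$, with constants independent of $r$ and $\tau_0$. The extensions for different $\tau_0$ fit together because they agree for real arguments. The inverse function theorem also shows that $\gamma_r$ meets a small disc $|\xi|<\text{const}$ in a single arc. Thus $\Psi_r$ is injective if $s_0$ is small.

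For real $t$ the closed curve $v=f_r(\tau,t)$ is all of $\gamma_{rt}$, since the latter is connected. Therefore $2\pi r\langle f_r\rangle(t)=\cA(rt)-\cA(r)$, and Lemma~\ref{lem:robin}~b) gives the limit for real $t$. By Vitali's theorem the convergence is uniform on the complex disc, after decreasing $s_1$.
\end{proof}

Finally we state the KAM theorem which we use. It is the classical theorem with an estimate of the measure. What matters for us is that its constants depend polynomially on the data. The form below follows from the explicit bounds of Biasco and Chierchia \cite[Theorem~1]{biasco-chierchia} when each parameter is estimated by a power of $\Lambda$. For a single torus see also \cite{chierchia-koudjinan}.

\begin{Thm}\label{thm:kam}
For every integer $l\ge2$ there is $A>0$ with the following property. Let $\Lambda\ge2$, and let $Y\subset\R^l$ have diameter at most $\Lambda$. Let $H_0(I)$ and $H_1(I,\varphi)$ be real analytic and holomorphic on the complex $1/\Lambda$-neighborhood of $Y\times\T^l$, and let $\|\cdot\|$ be the supremum over this neighborhood. Suppose that
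\[
\|H_0''\|\le\Lambda,\qquad\inf_Y|\det H_0''|\ge\Lambda^{-1},\qquad\|H_1\|\le\Lambda^{-A}.
\]
Then, for the symplectic form $\sum_k dI_k\wedge d\varphi_k$, the real part of this neighborhood contains a measurable union of KAM tori of $H_0+H_1$ which covers $Y\times\T^l$ up to a set of measure at most $\Lambda^A\|H_1\|^{1/2}$.
\end{Thm}

\section{Reduction to a nearly integrable system}\label{sec:reduction}

In this section $\eps>0$ is a small parameter, and the constants in $O(\cdot)$ do not depend on it. Let $n\ge1$ and $\nu\in\{n-1,n\}$. For $(u,\theta,p,\tau)\in\R^n\times\T^n\times\R\times\T$ we consider the symplectic form and the Hamiltonian
\begin{equation}\label{eq:model}
\sum_{k=1}^n\rho_k\,du_k\wedge d\theta_k+dp\wedge d\tau,\qquad F=p+K(u,\theta,\tau).
\end{equation}
The Poisson bracket is
\[
\{F,\chi\}=\sum_{k=1}^n\frac1{\rho_k}\big(F_{\theta_k}\chi_{u_k}-F_{u_k}\chi_{\theta_k}\big)+F_\tau\chi_p-F_p\chi_\tau .
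\]
We use $(u,\theta,\tau)$ as coordinates on $\{F=0\}$, and we work on the complex domains
\[
\cD(s)=\big\{(u,\theta,\tau):|u-u^*|<s,\ |\operatorname{Im}\theta|<s,\ |\operatorname{Im}\tau|<s\sigma\big\}.
\]
The numbers $\rho_k\in\R\setminus\{0\}$ and $\sigma\in(0,1]$, and the functions $K$ and $K_0$ below, may depend on $\eps$. The point $u^*\in\R^n$, the numbers $s,b>0$ and the function $K_*$ are fixed. We assume:
\begin{itemize}
\item[(A1)] $\sigma\ge\eps^b$ and $\eps^b\le|\rho_k|\le\eps^{-b}$ for all $k$. Moreover $\rho_k/\rho_{k+1}=O(\eps)$ for $k<\nu$, and $\rho_k/\sigma=O(\eps)$ for $k\le\nu$. If $\nu<n$ then $1/\rho_n=O(\eps)$.
\item[(A2)] $K=K_0(u,\tau)+O(\eps)$ on $\cD(s)$, where $K$ and $K_0$ are holomorphic and real for real arguments. On $\cD(s)$ we have $K_0=O(1)$, and $1/\pa_{u_k}K_0=O(1)$ for $k\le\nu$.
\item[(A3)] $\langle K_0\rangle\to K_*$ uniformly for $|u-u^*|<s$ as $\eps\to0$, where $\det K_*''(u^*)\ne0$ and $\pa_{u_n}K_*(u^*)\ne0$.
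\end{itemize}
Thus $\theta_1,\dots,\theta_\nu$ are fast even on the short time scale $\sigma$ on which $K$ may vary. If $\nu<n$ then $\theta_n$ is slow compared with $\tau$. Note that the dependence of $K_0$ on $\tau$ need not be small.

We decrease $s$ so that $\det K_*''$ and $\pa_{u_n}K_*$ are bounded away from zero for $|u-u^*|<s$. Let $B$ be the real open ball with center $u^*$ and radius $s/4$.

\begin{Prop}\label{prop:tori}
Assume (A1)--(A3). Then the KAM tori of $F$ contained in $\{F=0,\ u\in B\}$ cover a proportion of $B\times\T^{n+1}$ which tends to $1$ as $\eps\to0$.
\end{Prop}

Theorem~\ref{thm:kam} does not apply directly, because $\eps$ is not small compared with the ratios of the $\rho_k$. We first improve the perturbation by the classical averaging over one fast angle (see \cite{neishtadt}), repeated $n+1$ times. A related KAM theorem for several time scales can be found in \cite{han-li-yi}.

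\begin{Lem}\label{lem:normal}
Set $b'=(n+2)(3b+1)$ and fix an integer $M\ge1$. For small $\eps$ there is a real analytic symplectic embedding $\Phi$, defined for $u\in B$, which preserves $\tau$, commutes with translations in $p$, changes $u$ by $O(\eps)$, and satisfies
\[
F\circ\Phi=p+Z(u)+W(u,\theta,\tau).
\]
Here $Z$ is holomorphic for $|u-u^*|<s/2$ and converges there uniformly to $K_*$. The function $W$ is holomorphic and $O(\eps^M)$ on the complex $\eps^{b'}$-neighborhood of $B\times\T^{n+1}$.
\end{Lem}

\begin{proof}
We remove the angles in the order $\theta_1,\dots,\theta_\nu,\tau$, followed by $\theta_n$ if $\nu<n$. Each of these $n+1$ stages consists of $M$ transformations. With each transformation we decrease the parameter of $\cD(\cdot)$ by a fixed amount, so that the total loss is less than $s/2$. By Cauchy's estimates, a derivative with respect to $u$ or $\theta$ then costs a factor $O(1)$, and a derivative with respect to $\tau$ costs a factor $O(1/\sigma)$. The constants may depend on $M$. We write $\|\cdot\|$ for the supremum over the current domain.

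\step{1}{A single transformation}
Suppose that the current function $K$ does not depend on the angles removed in earlier stages. Let $Z$ be its mean over the angle of the current stage, and let $Q=K-Z$. Let $\chi$ be a function which depends neither on $p$ nor on the removed angles, and let $X^\lambda$ be its Hamiltonian flow. Differentiating $(p+Z+\lambda Q)\circ X^\lambda$ with respect to $\lambda$ gives
\begin{equation}\label{eq:lie}
(p+K)\circ X^1=p+Z+\int_0^1\big(Q+\{p+Z,\chi\}+\lambda\{Q,\chi\}\big)\circ X^\lambda\,d\lambda .
\end{equation}
The flow preserves $\tau$. If $\theta_j$ has been removed, then $u_j$ is preserved as well, the index $j$ does not contribute to the brackets, and $\theta_j$ is found by a quadrature. We call the other pairs $(u_j,\theta_j)$ active. For the flow to exist it suffices that the active variables stay in the domain; the removed angles may take any complex values.

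In each stage we shall choose $\chi$ so that the active variables move by $O(\eps)$ and the integral in \eqref{eq:lie} is $O(\eps\|Q\|)$. Each transformation then reduces $\|Q\|$ by a factor $O(\eps)$. After $M$ transformations $Q=O(\eps^M)$. We put this remainder aside and begin the next stage with $p+Z$.

\step{2}{Removal of $\theta_k$ for $k\le\nu$}
Here $Z=K_0+O(\eps)$ and $Q=O(\eps)$. By (A2) we can define
\begin{equation}\label{eq:chi}
\chi=\frac{\rho_k}{Z_{u_k}}\int_0^{\theta_k}Q\,d\theta_k=O\big(|\rho_k|\,\|Q\|\big).
\end{equation}
This function is periodic because $Q$ has mean zero. The active indices are $j\ge k$, and $\rho_k/\rho_j=O(\eps)$ for $j>k$ by (A1). Hence the active variables move by $O(\|Q\|)$, and $\{Q,\chi\}=O(\|Q\|^2)$. The index $k$ contributes exactly $-Q$ to $\{p+Z,\chi\}$, so
\[
Q+\{p+Z,\chi\}=O\Big(\sum_{j>k}\Big|\frac{\rho_k}{\rho_j}\Big|+\frac{|\rho_k|}\sigma\Big)\|Q\|=O(\eps\|Q\|).
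\]

\step{3}{Removal of $\tau$ and of the slow angle}
For the angle $\tau$ we have $Z=\langle K_0\rangle+O(\eps)$ and $Q=O(1)$. We take $\chi=\int_0^\tau Q\,d\tau=O(\|Q\|)$, so that $Q+\{p,\chi\}=0$. If $\nu=n$ there is no active pair, and the integral in \eqref{eq:lie} vanishes. If $\nu<n$ then only $(u_n,\theta_n)$ is active. Since $1/\rho_n=O(\eps)$, its displacement and the brackets $\{Z,\chi\}$ and $\{Q,\chi\}$ are $O(\eps\|Q\|)$.

If $\nu<n$ we are left with a function $K=\langle K_0\rangle+O(\eps)$ of $(u,\theta_n)$. By (A3) we may use \eqref{eq:chi} with $k=n$. Now $\chi_\tau=0$, so $Q+\{p+Z,\chi\}=0$, while $\{Q,\chi\}=O(\|Q\|^2)$ and $Q=O(\eps)$. In both cases we end with $Z(u)=\langle K_0\rangle+O(\eps)$.

\step{4}{The remainders}
Let $\Phi_j$ be the composition of the transformations of stage $j$, and let $W_j$ be the remainder put aside at its end. Then $\Phi=\Phi_1\circ\dots\circ\Phi_{n+1}$ satisfies $F\circ\Phi=p+Z+W$ with
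\[
W=\sum_{j=1}^{n+1}W_j\circ\Phi_{j+1}\circ\dots\circ\Phi_{n+1}.
\]
Each $W_j$ is $O(\eps^M)$ on $\cD(s/2)$ and does not depend on $p$, so we may disregard this variable. The map $\Phi_j$ is holomorphic on $\cD(s/2)$ and moves $u$ by $O(\eps)$. It moves the angles by $O(\eps^{-2b})$, because every $\chi$ and every $1/\rho_k$ is $O(\eps^{-b})$. Its derivative on $\cD(s/3)$ is therefore $O(\eps^{-3b})$. Since $\Phi_j$ is real, for small $\eps$ it increases the distance from the real points by a factor of at most $\eps^{-3b-1}$. By the choice of $b'$, all the above compositions map the $\eps^{b'}$-neighborhood of $B\times\T^{n+1}$ into $\cD(s/3)$. The estimate for $W$ follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tori}]
Let $\widetilde F=F\circ\Phi$. This function is linear in $p$. Following a device of Poincar\'e we pass to its square, writing $\frac12\widetilde F^2=H_0+H_1$ with
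\[
H_0=\tfrac12(p+Z)^2,\qquad H_1=(p+Z)W+\tfrac12W^2 .
\]
The actions conjugate to $(\theta,\tau)$ are $I=(\rho_1u_1,\dots,\rho_nu_n,p)$, and
\[
\det\pa_I^2H_0=(p+Z)^n\,\det Z''(u)\,\prod_{k=1}^n\rho_k^{-2}.
\]
Let $B'\subset B$ be the concentric ball of radius $s/4-\sqrt\eps$, and let
\[
Y=\{I:u\in B',\ 1\le p+Z(u)\le2\}.
\]
By (A1), (A3) and Lemma~\ref{lem:normal}, the conditions of Theorem~\ref{thm:kam} on $Y$, on $H_0$ and on the domain of holomorphy hold with $\Lambda=\eps^{-b''}$. Here $b''$ depends only on $b$ and $n$, and not on $M$. Since $\|H_1\|=O(\eps^M)$, the theorem applies if we fix $M>2(Ab''+nb)$. In the variables $(u,\theta,p,\tau)$ the exceptional set has measure
\[
O\big(\eps^{M/2-Ab''-nb}\big)=o(1).
\]

Each of the tori lies in a level set of $\widetilde F$. By Fubini's theorem there is $e\in[5/4,7/4]$ such that the tori in $\{\widetilde F=e\}$ cover $B'\times\T^{n+1}$ up to measure $o(1)$. On this level the vector fields of $\frac12\widetilde F^2$ and $\widetilde F$ differ by the constant factor $e$. The translation $p\mapsto p-e$ therefore carries these tori to KAM tori of $\widetilde F$ in $\{\widetilde F=0\}$. The map $\Phi$ takes them into $\{F=0,\ u\in B\}$. It preserves the measure $du\,d\theta\,d\tau$, being symplectic in $(u,\theta)$ for each fixed $\tau$. The proposition follows.
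\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix $E\in\R$. The case $N=2$, $\Ga_1\Ga_2<0$ is postponed to the last step.

\step{1}{Choice of the cluster}
There are two vortices of the same sign. If $\sum_k\Ga_k\ne0$, we set $m=N$ and let the cluster consist of all vortices. Otherwise $N\ge3$. In this case we set $m=N-1$, give the label $N$ to a vortex different from those two, and let the cluster consist of the others. In both cases the cluster has total strength $S\ne0$ and contains two vortices of the same sign.

We can label the cluster so that
\begin{equation}\label{eq:order}
\Ga_1\Ga_2>0\qquad\text{and}\qquad S_k:=\Ga_1+\dots+\Ga_k\ne0\quad\text{for }k=1,\dots,m.
\end{equation}
Indeed, if at least two of its members have the sign of $S$, we list all members of this sign first. If only one has the sign of $S$, we list it last.

Set $n=N-1$, $\nu=m-1$, $V=\sum_{k\le m}\Ga_k^2$, and for $k=1,\dots,\nu$
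\[
c_k=S_k\Ga_{k+1},\qquad\mu_k=\frac{c_k}{S_{k+1}},\qquad\beta_k=\frac{c_k}{S^2}.
\]
These numbers are nonzero, and
\begin{equation}\label{eq:sum}
\sum_{k=1}^\nu c_k=\frac{S^2-V}2,\qquad\text{hence}\qquad\beta:=\sum_{k=1}^\nu\beta_k<\frac12 .
\end{equation}

We use Jacobi coordinates, as in \cite{khanin,lim}:
\[
\zeta_k=\frac1{S_k}\sum_{j\le k}\Ga_jz_j,\qquad w_k=z_{k+1}-\zeta_k,\qquad\zeta=\zeta_m .
\]
The identity $S_k\,dA(\zeta_k)+\Ga_{k+1}\,dA(z_{k+1})=S_{k+1}\,dA(\zeta_{k+1})+\mu_k\,dA(w_k)$ gives
\begin{equation}\label{eq:jacobi}
\sum_{k=1}^m\Ga_k\,dA(z_k)=S\,dA(\zeta)+\sum_{k=1}^\nu\mu_k\,dA(w_k).
\end{equation}
For $j\le k$ the vector $z_{k+1}-z_j-w_k$ is a fixed real linear combination of $w_1,\dots,w_{k-1}$. For $j\le m$ the vector $z_j-\zeta$ is a fixed real linear combination of $w_1,\dots,w_\nu$.

\step{2}{The remaining vortex}
Suppose that $m<N$. The Hamiltonian of the vortex $z_N$ alone is
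\[
H_*=\tfrac12\Ga_N^2\log R+q(\Ga_NU).
\]
It tends to $-\infty$ at $\pa_0\Om$. By Lemma~\ref{lem:robin} we have $|\nabla\log R|\ge c/R$ and $\nabla U=O(R^{\alpha-1})$, so $H_*$ has no critical points near $\pa_0\Om$. Hence there is an annulus which is foliated by closed regular level lines of $H_*$, one for each sufficiently negative value. On it we take analytic action-angle variables $(u_n,\theta_n)$ with $dA=du_n\wedge d\theta_n$, where $u_n$ is the area of the part of the annulus below the given level. Then $H_*=E_*(u_n)$, with $E_*'>0$ and $E_*(u_n)\to-\infty$ as $u_n\to0$. The function
\[
\omega(u_n)=\exp\Big(-\frac{2E_*(u_n)}{(1-\beta)S^2}\Big)
\]
is unbounded as $u_n\to0$, so it is not affine. We fix $u_n^*$ with
\begin{equation}\label{eq:omega}
\omega''(u_n^*)\ne0 .
\end{equation}
From now on $u_n$ stays near $u_n^*$, so that $z_N$ stays in a fixed compact subset of $\Om$. If $m=N$, all terms containing $E_*$ are to be omitted below.

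\step{3}{Scaling and expansion of the Hamiltonian}
Put $a_k=m-k$ for $2\le k\le\nu$. Since $c_1>0$ by \eqref{eq:order}, we can fix $a_1\ge m-1$ so large that
\[
a_*:=\sum_{k=1}^\nu c_ka_k>0 .
\]
For small $\de>0$ we define $r$ by
\begin{equation}\label{eq:r}
\frac V2\log r-a_*\log\de+E_*(u_n^*)=E .
\end{equation}
Thus $r$ is a constant multiple of $\de^{2a_*/V}$, and $r\to0$ as $\de\to0$. This is the balance announced after \eqref{eq:balance}. We set $\eps=\max\{\de,r^\alpha\}$ and
\[
\zeta=\Psi_r(\tau,v),\qquad w_k=r_k\sqrt{u_k}\,e^{i\theta_k},\qquad r_k=r\de^{a_k},\qquad u_k^*=1\qquad(k\le\nu).
\]
Then $r_k\le\de r_{k+1}$ and $r_\nu\le\de r$. For small $\de$, and for $u$ near $u^*$ and $v$ near $0$, the variables $(u,\theta,\tau,v)$ are coordinates on an open set of collision-free configurations.

The following estimates hold for the holomorphic extensions to $\cD(s)\times\{|v|<s_0\}$, where $\sigma=r$ and $s$ is small and fixed. By the last two sentences of Step~1,
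\[
\log|z_{k+1}-z_j|=\log r_k+\tfrac12\log u_k+O(\de)\qquad\text{for }j\le k\le\nu,
\]
and $z_j-\zeta=O(\de r)$ for $j\le m$. Lemmas~\ref{lem:robin}~c) and \ref{lem:coord}~b), together with Cauchy's estimates, give
\[
g(z_j,z_k)=-\log R(\zeta)+O(\de),\qquad U(z_j)=O(r^\alpha)\qquad\text{for }j,k\le m.
\]
If $m<N$ they also give $G(z_j,z_N)=O(r^\alpha)$. Substituting into \eqref{eq:H} we obtain
\[
H_\Om=\frac{S^2}2\log R(\zeta)-\sum_{k=1}^\nu c_k\Big(\log r_k+\frac12\log u_k\Big)+E_*(u_n)+O(\eps).
\]
By \eqref{eq:sum} and \eqref{eq:r} the divergent terms cancel, and
\begin{equation}\label{eq:expansion}
H_\Om-E=\frac{S^2}2\Big(\log\frac{R(\Psi_r(\tau,v))}r-\log T(u)\Big)+O(\eps),
\end{equation}
where
\[
T(u)=\exp\Big(-\frac2{S^2}\big(E_*(u_n)-E_*(u_n^*)\big)\Big)\prod_{k=1}^\nu u_k^{\beta_k}.
\]
The function $T$ does not depend on $\de$, and $T(u^*)=1$.

\step{4}{Reduction to the energy surface}
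We decrease $s$ so that $s<s_1$ and $|T-1|<s_1/2$ on $\cD(s)$. By \eqref{eq:expansion} and Lemma~\ref{lem:coord}~c), the equation $H_\Om=E$ is solved by the fixed point of a map $v\mapsto f_r\big(\tau,T(u)e^{O(\eps)}\big)$. By Cauchy's estimates this map is a contraction of the disc $|v|\le s_0/2$. We obtain a holomorphic solution
\[
v=K(u,\theta,\tau)=K_0(u,\tau)+O(\eps),\qquad K_0(u,\tau)=f_r\big(\tau,T(u)\big),
\]
on $\cD(s)$, which is real for real arguments. Along it $|\pa_vH_\Om|$ lies between two positive constants.

Set $p=-v$. By \eqref{eq:jacobi} and Lemma~\ref{lem:coord}~a), the symplectic form divided by $Sr$ is the form in \eqref{eq:model}, with
\[
\rho_k=\frac{\mu_k}{2S}\,r\de^{2a_k}\quad(k\le\nu),\qquad\rho_n=\frac{\Ga_N}{Sr}\quad\text{if }\nu<n .
\]
The graph $v=K$ is an open part of $\Si_E$, and it is the level set $\{F=0\}$ of $F=p+K$.

Assumption (A1) follows from these formulas, because $r$ and $\eps$ are comparable to fixed positive powers of $\de$, and $r\le\eps$. None of the partial derivatives of $T$ vanishes at $u^*$, so (A2) follows from Lemma~\ref{lem:coord}~c). The same lemma gives
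\[
\langle K_0\rangle\to K_*=\frac L{4\pi}(T-1).
\]
For (A3) it remains to show that $T''(u^*)$ is invertible. We have $T''=(\log T)''+\nabla\log T\otimes\nabla\log T$ at $u^*$, and $(\log T)''$ is diagonal. For a diagonal matrix with entries $d_k$ and a vector $x$,
\[
\det\big(\operatorname{diag}(d_k)+x\otimes x\big)=\prod_kd_k+\sum_kx_k^2\prod_{j\ne k}d_j .
\]
In our case $x_k=\beta_k$ and $d_k=-\beta_k$ for $k\le\nu$. If $\nu=n$ this yields
\begin{equation}\label{eq:det}
\det T''(u^*)=(1-\beta)\prod_{k=1}^\nu(-\beta_k).
\end{equation}
If $\nu<n$ then $x_n=(1-\beta)(\log\omega)'$ and $d_n=(1-\beta)(\log\omega)''$, so
\[
\det T''(u^*)=\big((1-\beta)d_n+x_n^2\big)\prod_{k=1}^\nu(-\beta_k)
=(1-\beta)^2\,\frac{\omega''(u_n^*)}{\omega(u_n^*)}\prod_{k=1}^\nu(-\beta_k).
\]
Both expressions are nonzero by \eqref{eq:sum} and \eqref{eq:omega}.

\step{5}{Invariant tori and non-ergodicity}
Let $\cO_\de\subset\Si_E$ be the graph of $K$ over $B\times\T^{n+1}$. On it the vortices of the cluster lie within $O(r)$ of each other and of $\pa_0\Om$. The density of the Liouville measure with respect to $du\,d\theta\,d\tau$ is a constant multiple of $1/|\pa_vH_\Om|$. By Proposition~\ref{prop:tori}, the proportion of $\cO_\de$ covered by KAM tori of $F$ therefore tends to $1$.

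On the common level set the vector field of (HS) is a multiple of that of $F$ by a nowhere vanishing analytic function. On each torus (HS) thus reads $\dot\varphi=\lambda(\varphi)\varpi$, with $\varpi\in\R^N$ Diophantine and $\lambda\ne0$. The equation $1+\varpi\cdot\nabla\psi=\lambda_0/\lambda$ has an analytic solution $\psi$ on $\T^N$ if $1/\lambda_0$ is the mean of $1/\lambda$. The map $\varphi\mapsto\varphi+\psi(\varphi)\varpi$ has Jacobian determinant $\lambda_0/\lambda>0$ and is homotopic to the identity, so it is a diffeomorphism. It conjugates the flow to the linear flow with frequency $\lambda_0\varpi$. Hence the tori are KAM tori of (HS).

Take a countable base of nonempty open subsets of $\cO_\de$. Each torus is compact and has dimension $N<2N-1$, so it misses some member of the base. Consequently there is one member $O$ such that the union of the tori missing $O$ is not a null set. The union of all orbits which meet $O$ is open and invariant, and it is disjoint from these tori. Both this set and its complement have positive measure. Thus (HS) is not ergodic on $\Si_E$, nor on the connected component of $\Si_E$ which contains $\cO_\de$.

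\step{6}{Two vortices of opposite sign}
Let the cluster consist of $z_1$ alone, so that $m=1$, $\nu=0$, $n=1$ and $\beta=a_*=0$, and treat $z_2$ as in Step~2. Now \eqref{eq:r} determines $r$ as a function of $E$, and $r\to0$ as $E\to-\infty$. Steps 3--5 apply with $\eps=r^\alpha$ and without the parameter $\de$. They give the assertion for all sufficiently negative $E$. \qed

\section{Proof of Theorem \ref{thm:torus}}\label{sec:torus}

Label the vortices so that $\Ga_1=1$, $\Ga_k=(-1)^k$ for $2\le k\le N-1$, and $\Ga_N=-1$. Let the first $N-1$ vortices form a small cluster, with Jacobi coordinates $\zeta,w_1,\dots,w_{N-2}$ as in Section~\ref{sec:proof}. Then $S=1$, and $c_k=1$ for odd $k$ and $c_k=-2$ for even $k$. Fixing the impulse means that $z_N=\zeta-P$. Hence the $w_k$ are coordinates on an open part of the reduced phase space, and by \eqref{eq:jacobi} the reduced symplectic form is $\sum_k\mu_k\,dA(w_k)$.

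Write $w_k=r_k\sqrt{u_k}\,e^{i\theta_k}$ with $u_k$ near $1$. Suppose that $r_k/r_{k+1}=O(\de)$ and $r_{N-2}=\de$. Since $P\ne0$, the function $G_X$ is analytic near $P$. As in Step~3 we get, on a fixed complex domain,
\[
H_X=E_0-\sum_{k=1}^{N-2}c_k\Big(\log r_k+\frac12\log u_k\Big)+O(\de),
\]
where $E_0$ depends only on $X$, $N$ and $P$. We choose $r_k=\de^{N-1-k}$ for $2\le k\le N-2$, and
\[
r_1=e^{E_0-E}\prod_{k=2}^{N-2}r_k^{-c_k}
=e^{E_0-E}\,\frac{r_2^2}{r_3}\cdot\frac{r_4^2}{r_5}\cdots\frac{r_{N-4}^2}{r_{N-3}}\cdot r_{N-2}^2 .
\]
For $N=4$ only the last factor of the product is present. In every case $r_1$ is a constant multiple of a power of $\de$, and $r_1/r_2=O(\de)$ as required. With this choice
\[
H_X-E=-\frac12\sum_{k=1}^{N-2}c_k\log u_k+O(\de).
\]

Set $n=\nu=N-3$, $\tau=\theta_{N-2}$ and $p=u_{N-2}$. Since $c_{N-2}=-2$, the energy surface is given by $p+K=0$, where
\[
K=-T(u)+O(\de),\qquad T(u)=\prod_{k=1}^nu_k^{\beta_k},\qquad\beta_k=\frac{c_k}2 .
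\]
Up to a constant factor the symplectic form is that in \eqref{eq:model}, with $\rho_k=\mu_kr_k^2/(\mu_{N-2}r_{N-2}^2)$. Assumptions (A1) and (A2) hold with $\sigma=1$, $\eps=\de$ and $u^*=(1,\dots,1)$. Finally $\sum_k\beta_k=(6-N)/4\ne1$, so (A3) follows from the computation \eqref{eq:det}. Proposition~\ref{prop:tori} provides tori of dimension $N-2$ in the energy surface, which has dimension $2N-5>N-2$. The argument of Step~5 completes the proof. \qed

\end{document}
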